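\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\R{{\bf R}}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\E{\mathcal{E}}
\def\A{\mathcal{A}}
\def\p{\mathfrak{p}}

\begin{document}

\title{Saari's Conjecture Holds for All but Finitely Many Power Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Saari's conjecture says that a solution of the $N$-body problem with constant moment of inertia is a relative equilibrium. His homographic conjecture says, more generally, that a solution with constant configurational measure keeps its shape. We prove both, in the plane and in space, for every $N$ and all positive masses, for the potential $r^{-\alpha}$ with $\alpha$ any positive irrational number. For each $N$ they hold for all but finitely many real exponents, and we show that the number of exceptions grows with $N$. For the logarithmic potential they hold for generic masses. The proofs combine a maximum principle on the Zariski closure of a trajectory with functional transcendence. We do not decide whether Newton's exponent $\alpha=1$ is exceptional.
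\end{abstract}

\maketitle

\section{Introduction}

Consider $N\ge2$ bodies with masses $m_i>0$ and positions $q_i\in\R^d$, attracting one another according to a power law:
\begin{equation}\label{newton}
m_i\ddot q_i=-\frac{\partial V}{\partial q_i}
=\sum_{j\ne i}c_{ij}\frac{q_j-q_i}{r_{ij}^{\alpha+2}},
\qquad r_{ij}=|q_i-q_j|.
\end{equation}
The potential is
\[
V=-\frac1\alpha\sum_{i<j}c_{ij}r_{ij}^{-\alpha}\quad(\alpha\ne0),
\qquad
V=\sum_{i<j}c_{ij}\log r_{ij}\quad(\alpha=0).
\]
The usual \emph{couplings} are $c_{ij}=m_im_j$, and then $\alpha=1$ is Newton's problem. We allow arbitrary positive couplings $c_{ij}=c_{ji}$. Solutions are collision-free, are defined on an open interval, and have their centre of mass fixed at the origin. They are real analytic.

The \emph{moment of inertia} and the \emph{configurational measure} are
\[
I=\sum_i m_i|q_i|^2,\qquad \mu=V\big(q/\sqrt I\big).
\]
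A solution is \emph{homographic} if all the ratios $r_{ij}/\sqrt I$ are constant. It is a \emph{relative equilibrium} if it is a uniform rigid rotation. Homographic solutions have constant $\mu$, and relative equilibria have constant $I$. D.~Saari proposed the converse statements \cite{Saa70,Saa05}, which are studied for general exponents in the following form (see \cite{Rob06,DFPS08}).
\begin{verse}
\textbf{Saari's Conjecture:} For $d\le3$ and $\alpha\ne2$, a solution with constant $I$ is a relative equilibrium.

\textbf{Saari's Homographic Conjecture:} For $d\le 3$, a solution with constant $\mu$ is homographic.
\end{verse}
The second conjecture implies the first.

For the Newtonian three-body problem, the first conjecture was proved by C.~McCord \cite{McC04} for equal masses in the plane, and by R.~Moeckel \cite{Moe05,Moe08} in general. T.~Fujiwara, H.~Fukuda, H.~Ozaki and T.~Taniguchi \cite{FFOT15} proved the second for three bodies in the plane with $\alpha=1,2$. Very recently A.~Mitra and P.~M.~Cao \cite{MC26} gave a computer-assisted proof of the first for four equal Newtonian masses in the plane, and Q.~Zhou \cite{Zho26} treated the restricted problem. For arbitrary $N$ there are results on special motions, such as collinear ones \cite{DPS05} and those of elliptical type \cite{YZ16}. Counterexamples are known for $\alpha=\pm2$ and when one mass is negative \cite{Rob06,San04}. (General proofs were announced in arXiv:2212.09718 and arXiv:2212.10148. We have not verified them and make no use of them. The later papers \cite{MC26,Zho26} continue to treat special cases.)

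T.~Schmah and C.~Stoica \cite{SS07} used jet transversality to show that generalisations of the first conjecture hold for generic vector fields and for generic potentials. Their potentials form a residual subset of the space of all smooth functions of the configuration, so their theorem does not reach any specified potential, or any family of rotation-invariant ones. They pointed to potentials built from powers of the distances, and to genericity in the masses, as more relevant and more difficult cases.

In this paper the only parameter that has to be generic is the exponent, and the condition on it is explicit. In Section \ref{sectpos} we prove that \emph{both conjectures hold for every $N$, all positive masses and every irrational $\alpha>0$} (Theorem \ref{main} and Corollary \ref{saari}). The same proof gives both conjectures for the logarithmic potential with generic masses. In Section \ref{sectfin} we treat negative exponents and deduce that, \emph{for each $N$, both conjectures hold for all masses outside a finite set of real exponents} (Theorem \ref{finite}). In particular they hold on a punctured neighbourhood of $\alpha=1$. No finite set works for every $N$ (Theorem \ref{examples}). Our method does not settle $\alpha=1$ itself. Sections \ref{secttrans} and \ref{sectcomp} contain the tools.

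The idea is easiest to see for a planar solution with constant $I$. Treat the quantities $u_{ij}=c_{ij}r_{ij}^{-\alpha}$ as new unknowns. The equations of motion become algebraic, and the couplings $c_{ij}=u_{ij}r_{ij}^\alpha$ become first integrals, which are transcendental when $\alpha$ is irrational. Among all constant-inertia solutions with the same inertia, kinetic energy and angular momentum as the given one, choose one that maximises a generic positive combination of the $\log c_{ij}$. A logarithmic one-form then vanishes on the Zariski closure of this solution, and its residues force every distance to be constant. So the maximiser gives equality in Sundman's inequality. That inequality involves only the three quantities held fixed, so the given solution also gives equality, and it is a relative equilibrium.

\section{Transcendence}\label{secttrans}

We recall two classical results and deduce from them Theorem \ref{critical}, on which all our positive results rest. The first goes back to Ax \cite{Ax71} and Rosenlicht \cite{Ros76}. We write $\Omega_{F/k}$ for the K\"ahler differentials of a field extension.

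\begin{lemma}[Logarithmic forms]\label{logforms}
Let $\R\subseteq k\subseteq F$ be fields, with $F$ finitely generated over $k$. Let $\lambda_1,\dots,\lambda_r\in\R$ be linearly independent over $\Q$, and let $f_1,\dots,f_r\in F\setminus\{0\}$. If $\sum\lambda_j\,df_j/f_j=0$ in $\Omega_{F/k}$, then every $f_j$ is algebraic over $k$.
\end{lemma}

\begin{proof}
Suppose $f_1$ is transcendental. Extend it to a transcendence basis and adjoin the other members of the basis to $k$. Then $F$ is a function field in one variable, and $f_1$ vanishes at some place. The residue at that place gives $\sum\lambda_j\operatorname{ord}f_j=0$ with $\operatorname{ord}f_1\ne0$, a contradiction.
\end{proof}

\begin{theorem}[Ax \cite{Ax71}]\label{ax}
Let $y_1,\dots,y_n$, $n\ge1$, be real analytic functions on an interval, linearly independent over $\Q$ modulo constants. Then the field $\R(y_1,\dots,y_n,e^{y_1},\dots,e^{y_n})$ has transcendence degree at least $n+1$ over $\R$.
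\end{theorem}

Fix a positive analytic function $I$ on an open interval $T$. Later it will be the moment of inertia of a solution.

\begin{definition}
A \emph{power function} is a function $bI^g$ with constants $b>0$ and $g\in\R$. An analytic function on $T$ is \emph{radial} if it is algebraic over the field generated over $\R$ by $\log I$ and all the power functions.
\end{definition}

\begin{lemma}\label{power}
Let $f_1,\dots,f_r$ be positive radial functions, and let $\lambda_1,\dots,\lambda_r\in\R$ be linearly independent over $\Q$. If $\prod f_j^{\lambda_j}$ is a power function, then so is every $f_j$.
\end{lemma}

\begin{proof}
If $I$ is constant, all radial functions are constant. Suppose it is not. Choose $g_1=1,g_2,\dots,g_l$, linearly independent over $\Q$, such that the $f_j$ are algebraic over $\R(\log I,I^{g_1},\dots,I^{g_l})$. In the space $\mathcal O$ of analytic functions modulo constants, let $W_0$ be the $\Q$-span of the $g_i\log I$, and let $W$ be the $\Q$-span of $W_0$ and the $\log f_j$. Extend the $g_i\log I$ to a basis $y_1,\dots,y_n$ of $W$ using some of the $\log f_j$.

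Let $\mathcal K$ be the kernel of the natural map $\R\otimes_\Q W\to\mathcal O$. The field $\R(y_1,\dots,y_n)$ has transcendence degree at most $n-\dim\mathcal K$, and it contains $\log I$. Adjoining the $e^{y_i}$ raises the degree by at most $l$. Theorem \ref{ax} therefore gives $\dim\mathcal K\le l-1$. But $\mathcal K\cap(\R\otimes W_0)$ already has dimension $l-1$, so $\mathcal K\subseteq\R\otimes W_0$.

By hypothesis, $\sum\lambda_j\otimes\log f_j-g\otimes\log I$ lies in $\mathcal K$ for some $g$. Hence $\sum\lambda_j\otimes\log f_j$ vanishes in $\R\otimes(W/W_0)$. Since the $\lambda_j$ are independent over $\Q$, every $\log f_j$ lies in $W_0$.
\end{proof}

Now let $P$ be the complement of the zero set of a polynomial $h_0$ in a finite-dimensional real vector space. Let $\A$ be the ring generated by the real polynomials and $1/h_0$. For an analytic curve $\gamma:T\to P$, put
\[
\p(\gamma)=\{h\in\A: h\circ\gamma=0\},\qquad
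Y(\gamma)=\{x\in P: h(x)=0\text{ for all }h\in\p(\gamma)\}.
\]
The set $Y(\gamma)$ is the real Zariski closure of $\gamma$. The ideal $\p(\gamma)$ is prime, by analyticity.

\begin{theorem}[Curves of critical points]\label{critical}
Let $\pi=(\pi_1,\dots,\pi_p)$ and $f_1,\dots,f_r$ be given by elements of $\A$, with each $\pi_k\circ\gamma$ radial and each $f_j\circ\gamma$ positive. Let $\Phi=\sum\lambda_j\log f_j$, where the $\lambda_j\in\R$ are linearly independent over $\Q$. Suppose that
\begin{enumerate}
\item[(a)] $\exp(\Phi\circ\gamma)$ is a power function;
\item[(b)] for every $t\in T$, the derivative of $\Phi$ at $\gamma(t)$ vanishes along every analytic arc through $\gamma(t)$ in $Y(\gamma)$ on which $\pi$ is constant.
\end{enumerate}
Then every $f_j\circ\gamma$ is a power function.
\end{theorem}

\begin{proof}
Let $F$ be the fraction field of $\A/\p(\gamma)$, and let $k=\R(\pi_1,\dots,\pi_p)\subseteq F$. Choose a transcendence basis $y_1,\dots,y_l$ of $k$ over $\R$ among the components of $\pi$. Extend it by elements of $\A$ to a transcendence basis $y_1,\dots,y_n$ of $F$.

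Since the characteristic is zero, there is an $h\in\A\setminus\p(\gamma)$, which we take divisible by all the $f_j$, such that $B=(\A/\p(\gamma))[1/h]$ is \'etale over $\R[y_1,\dots,y_n]$. Thus the $dy_i$ are a basis of $\Omega_{B/\R}$. By the implicit function theorem, $Y(\gamma)\cap\{h\ne0\}$ is an analytic manifold with local coordinates $y_1,\dots,y_n$. Write
\[
\sum_j\lambda_j\frac{df_j}{f_j}=\sum_{i=1}^n b_i\,dy_i,\qquad b_i\in B.
\]

The components of $\pi$ are algebraic over $\R(y_1,\dots,y_l)$, so $d\pi$ involves only $dy_1,\dots,dy_l$. Hence $\pi$ is constant on the $y_i$-coordinate lines for $i>l$. By (b), $b_i(\gamma(t))=0$ whenever $i>l$ and $h(\gamma(t))\ne0$. By the definition of $\p(\gamma)$, this means that $b_i=0$ in $F$ for $i>l$.

So $\sum\lambda_j\,df_j/f_j=0$ in $\Omega_{F/k}$. By Lemma \ref{logforms} the $f_j$ are algebraic over $k$, and so the $f_j\circ\gamma$ are radial. Now apply (a) and Lemma \ref{power}.
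\end{proof}

\section{Solutions of constant measure and their companions}\label{sectcomp}

We first rewrite \eqref{newton} as an algebraic vector field. Put $\beta=\alpha/2$ and let $\E$ be the set of pairs $e=\{i,j\}$. For $i<j$ write $q_e=q_i-q_j$, $v_e=v_i-v_j$, $s_e=|q_e|^2$ and $m_e=m_im_j$. Let $P$ be the set of all
\[
(q,v,u)\in\R^{dN}\times\R^{dN}\times\R^{\E}
\]
with $\sum m_iq_i=\sum m_iv_i=0$ and $h_0=\prod s_eu_e\ne0$. Let $P_+$ be the open subset on which all $u_e>0$. The equations
\[
\dot q_i=v_i,\qquad
m_i\dot v_i=\sum_{j\ne i}u_{ij}\frac{q_j-q_i}{s_{ij}},\qquad
\dot u_e=-\alpha u_e\frac{q_e\cdot v_e}{s_e}
\]
define a vector field $X$, which acts as a derivation of $\A$. On $P_+$ it has the first integrals
\[
c_e=u_es_e^{\beta}.
\]
A \emph{trajectory} will mean an integral curve of $X$ in $P_+$. Trajectories are exactly the solutions of \eqref{newton}, for all choices of positive couplings.

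Besides $I$, the ring $\A$ contains
\begin{gather*}
J=\sum m_i\,q_i\cdot v_i,\qquad K=\sum m_i|v_i|^2,\qquad U=\sum u_e,\\
G=I\sum u_e\frac{q_e\cdot v_e}{s_e}-UJ,
\end{gather*}
and the entries of the conserved angular momentum $C=\sum m_i(v_iq_i^T-q_iv_i^T)$. Differentiation gives $\dot\mu=I^{\beta-1}G$ and
\begin{equation}\label{radial}
\dot I=2J,\quad \dot J=K-U,\quad
\dot K=-2\,\frac{UJ+G}{I},\quad \dot U=-\alpha\,\frac{UJ+G}{I}.
\end{equation}
So a trajectory has constant measure exactly when $G=0$ along it, and then \eqref{radial} is a closed system. In that case $U$ is a constant multiple of $I^{-\beta}$, $K$ is an affine function of $I^{-\beta}$ (of $\log I$ if $\beta=0$), and $IK-J^2$ is constant. In particular \emph{$I,J,K,U$ are radial along a trajectory of constant measure}. We also record the identity
\begin{equation}\label{leibniz}
\sum_e m_es_e=I\sum_i m_i .
\end{equation}

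\begin{lemma}\label{shape}
If every $s_e$ is a power function along a trajectory, then the trajectory is homographic.
\end{lemma}

\begin{proof}
This is clear if $I$ is constant. Otherwise write $s_e=b_eI^{g_e}$. By \eqref{leibniz}, $\sum m_eb_e\exp((g_e-1)x)$ is constant for $x$ in an interval. Its second derivative is positive unless every $g_e=1$.
\end{proof}

The next lemma is classical: it combines the equality case of Sundman's inequality with the Lagrange--Pizzetti description of homographic motions (see \cite{AC98}). The planar criterion has been used for Saari's conjectures in \cite{DFPS08,MC26}. We include a proof because our couplings are arbitrary. Put $|C|^2=\frac12\operatorname{tr}(CC^T)$ and
\[
A=IK-J^2-|C|^2 .
\]

\begin{lemma}\label{sundman}
Let $\alpha\ne2$ and $d\le3$. A trajectory is homographic if and only if $A=0$ along it. In that case
\[
q_i(t)=\rho(t)\exp(\tau(t)C)\,b_i,\qquad \rho=\sqrt I,\quad\dot\tau=1/I,
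\]
with constant vectors $b_i$, and either $C=0$ or all the bodies lie in the plane $\operatorname{im}C$.
\end{lemma}

\begin{proof}
The skew matrix $C$ has rank at most $2$. So $C=|C|\Theta$, where $\Theta$ is a quarter turn on $\operatorname{im}C$ and zero on its orthogonal complement. In the mass inner product, $\langle v,\Theta q\rangle=|C|$ and $\langle q,\Theta q\rangle=0$. Hence
\[
IA=\|Iv-Jq-Cq\|^2+|C|^2\big(I-\|\Theta q\|^2\big).
\]
Both terms are nonnegative. If $A=0$, both vanish, and this gives the stated form, which is homographic.

Conversely, suppose the trajectory is homographic. Then \eqref{newton} reads $m_i\ddot q_i=-\rho^{-\alpha-2}\sum_j\Delta_{ij}q_j$, where $\Delta$ is the Laplacian of the complete graph with constant positive weights. Diagonalising $\Delta$ with respect to the masses gives coordinates $x_1,\dots,x_{N-1}\in\R^d$ with
\begin{gather*}
I=\sum|x_a|^2,\qquad K=\sum|\dot x_a|^2,\qquad C=\sum(\dot x_ax_a^T-x_a\dot x_a^T),\\
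\ddot x_a=-\kappa_a\rho^{-\alpha-2}x_a,\qquad\kappa_a>0 .
\end{gather*}
Each $x_a\cdot x_b$ is a linear combination of the $s_e$, hence a constant multiple of $\rho^2$. Discard the $x_a$ that vanish and write $x_a=w_a\rho\,n_a$, with unit vectors $n_a$ and constants $w_a>0$ satisfying $\sum w_a^2=1$. Since $x_a$ moves under a central force, $n_a$ turns in a fixed plane at a constant rate $\ell_a\ge0$ with respect to $\tau$, and
\[
\ddot\rho=\ell_a^2\rho^{-3}-\kappa_a\rho^{-\alpha-1}.
\]

If all $\ell_a=0$, then $C=0$ and $IK=J^2$, so $A=0$. If $\ell_a=0<\ell_b$ for some $a,b$, then $\ddot\rho<0$ and $\ell_b^2=(\kappa_b-\kappa_a)\rho^{2-\alpha}$. This is impossible for $\alpha\ne2$.

Suppose then that all $\ell_a>0$. Write $n_a=\operatorname{Re}(\xi_ae^{i\ell_a\tau})$, where the real and imaginary parts of $\xi_a$ are orthonormal. Constancy of $n_a\cdot n_b$ gives $\xi_a^T\xi_b=0$, and it gives $\bar\xi_a^T\xi_b=0$ unless $\ell_a=\ell_b$. Moreover
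\[
-iC=\tfrac12\sum w_a^2\ell_a\big(\xi_a\bar\xi_a^T-\bar\xi_a\xi_a^T\big).
\]
So the Hermitian matrix $-iC$ is positive definite on the complex span of the $\xi_a$. It has at most one positive eigenvalue, so the $\xi_a$ are proportional, and the $\ell_a$ have a common value $\ell$. Thus $|C|=\ell$, $J=\rho\dot\rho$ and $K=\dot\rho^2+\ell^2/\rho^2$, which gives $A=0$.
\end{proof}

\begin{definition}
Let $\gamma$ be a trajectory of constant measure on $T$. A \emph{companion} of $\gamma$ is a trajectory on $T$ along which $I,J,K,U,C$ take the same values as along $\gamma$ at every time.
\end{definition}

A companion has the same masses as $\gamma$, but may have different couplings. It has constant measure, by \eqref{radial}, and it has the same $A$. The next two lemmas produce companions.

\begin{lemma}[Absence of collisions]\label{nocoll}
Suppose $\alpha$ is not a negative integer. Let $\gamma$ be a trajectory of constant measure on $T$. If another trajectory has the same $I,J,K,U,C$ as $\gamma$ on an open subinterval, then it extends to a companion of $\gamma$.
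\end{lemma}

\begin{proof}
By analyticity, the equalities persist as long as the second trajectory exists in $T$. Suppose its maximal interval has an endpoint in $T$, which we take to be $t=0$. Since $K$ is bounded near $0$, the positions are Lipschitz and have limits, and some $s_e$ must tend to zero. For $\alpha>0$ this contradicts $c_es_e^{-\beta}\le U$. For $\alpha=0$ it contradicts the constancy of $\sum c_e\log(s_e/I)$, whose terms are bounded above.

Let $\sigma=-\alpha>0$, so that $u_e=c_er_e^\sigma$, and let $n$ be the integer with $n-1<\sigma<n$. The derivatives of $q$ up to order $n$ are bounded near $0$. For $n=1$ we know this already. For $n\ge2$ it follows inductively from \eqref{newton}, because $x\mapsto|x|^{\sigma-2}x$ is of class $C^{n-2}$ on $\R^d$.

Let $U_0$ be the sum of the $u_e$ over the colliding pairs. The function $U$ is analytic at $0$, and the other $u_e$ have bounded derivatives up to order $n$. So $U_0$ is a polynomial of degree less than $n$ plus $O(|t|^n)$. Since also $U_0=O(|t|^\sigma)$, the polynomial is zero. Hence $U_0=o(|t|^\sigma)$, and $r_e=o(|t|)$ for every colliding pair.

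Take a maximal cluster of two or more bodies with a common limit. Define $I_1,K_1,U_1$ for this cluster, relative to its own centre of mass, and put $h=K_1/2+U_1/\sigma$. The accelerations caused by the outside bodies vary by $O(\sqrt{I_1})$ across the cluster. Therefore
\[
\ddot I_1=2K_1-2U_1+O(I_1),\qquad
\dot h=O\big(\sqrt{I_1K_1}\big),\qquad
\dot I_1=O\big(\sqrt{I_1K_1}\big).
\]
So $h$ has a limit $h_*$, and $I_1=2h_*t^2+o(t^2)$. As $I_1=o(t^2)$, we get $h_*=0$. The positive function $w=h+I_1$ then tends to zero in finite time while $\dot w=O(w)$, contradicting Gronwall's inequality.
\end{proof}

\begin{lemma}\label{companion}
Suppose $\alpha$ is not a negative integer. Let $\gamma$ be a trajectory of constant measure on $T$. Let $x\in Y(\gamma)\cap P_+$ have the same $I,J,K,U$ as $\gamma(t)$, for some $t\in T$. Then the trajectory through $x$ at time $t$ is a companion of $\gamma$ and lies in $Y(\gamma)$.
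\end{lemma}

\begin{proof}
If $h\in\p(\gamma)$, then $X^nh\in\p(\gamma)$ for all $n$. So all time derivatives of $h$ along the new trajectory vanish at $x$, and by analyticity $h$ vanishes along it. This applies to $G$ and to the entries of $C-C(\gamma)$. Uniqueness for \eqref{radial} with $G=0$ shows that $I,J,K,U$ agree with their values along $\gamma$ near time $t$. Now apply Lemma \ref{nocoll}.
\end{proof}

\section{Positive irrational exponents are never exceptional}\label{sectpos}

We now find a homographic companion by maximising a first integral. This step works in every dimension.

\begin{lemma}[Maximum principle]\label{maximum}
Suppose that $\alpha>0$ is irrational, or that $\alpha=0$ and the couplings of $\gamma^*$ are linearly independent over $\Q$. If $\gamma^*$ is a trajectory of constant measure, then $Y(\gamma^*)$ contains a homographic companion of $\gamma^*$.
\end{lemma}

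\begin{proof}
If $\alpha>0$, choose positive numbers $a_e$ that are linearly independent over $\Q(\beta)$, and put
\[
\Phi=\sum a_e\log c_e=\sum a_e\log u_e+\sum\beta a_e\log s_e .
\]
The coefficients $a_e,\beta a_e$ are positive. They are linearly independent over $\Q$ because $\beta$ is irrational. The function $\Phi$ is a first integral.

If $\alpha=0$, then on $Y(\gamma^*)$ the $u_e$ equal the couplings $c_e^*$ of $\gamma^*$. Put $\Phi=\sum c_e^*\log s_e$. Then $\Phi-(\sum c_e^*)\log I=2\mu$ is constant along every trajectory in $Y(\gamma^*)$.

In both cases let $\pi=(I,J,K,U)$, and for $t\in T$ put
\[
Y_t=\{x\in Y(\gamma^*)\cap P_+:\pi(x)=\pi(\gamma^*(t))\}.
\]
Fix $t_0\in T$. The set $Y_{t_0}$ is nonempty, bounded and closed in $P_+$. On it, $\Phi\to-\infty$ whenever some $s_e$ or $u_e$ tends to zero. So $\Phi$ attains a maximum on $Y_{t_0}$. Let $\gamma$ be the trajectory through a maximum point at time $t_0$. By Lemma \ref{companion} it is a companion of $\gamma^*$, and $Y(\gamma)\subseteq Y(\gamma^*)$.

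By the same lemma, the flow maps each $Y_t$ bijectively onto $Y_{t_0}$. In doing so it changes $\Phi$ by a constant that depends only on $t$. Hence $\gamma(t)$ maximises $\Phi$ on $Y_t$ for every $t$. This gives hypothesis (b) of Theorem \ref{critical}, and (a) was noted above. So every $s_e$ is a power function along $\gamma$, and $\gamma$ is homographic by Lemma \ref{shape}.
\end{proof}

\begin{theorem}\label{main}
Let $N\ge2$ and $d\le3$, and let the masses and couplings be positive. Suppose that $\alpha>0$ is irrational, or that $\alpha=0$ and the couplings are linearly independent over $\Q$. Then every solution of \eqref{newton} with constant configurational measure is homographic.
\end{theorem}

\begin{proof}
By Lemma \ref{maximum} the solution has a homographic companion. By Lemma \ref{sundman}, $A=0$ along the companion, and hence along the solution. By Lemma \ref{sundman} again, the solution is homographic.
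\end{proof}

\begin{corollary}\label{saari}
Under the same hypotheses, every solution with constant moment of inertia is a planar relative equilibrium.
\end{corollary}

\begin{proof}
By \eqref{radial}, $J=0$ and $K=U$, and then $\dot K=\dot U$ gives $(2-\alpha)G=0$. So the measure is constant and the solution is homographic. Since $A=0$, we have $|C|^2=IU>0$. Lemma \ref{sundman} now shows that the solution is a uniform rotation in the plane $\operatorname{im}C$.
\end{proof}

For the logarithmic potential with $c_{ij}=m_im_j$, the hypothesis holds for almost all masses. It holds, for example, when the masses are square roots of distinct primes.

A.~Chenciner asked what happens, possibly in higher dimensions, when the whole inertia tensor is fixed (see \cite{SS07}). If the tensor is fixed in the inertial frame, Lemma \ref{maximum} gives the answer for our exponents.

\begin{corollary}
Let $d$ be arbitrary and let $\alpha>0$ be irrational. If $S=\sum m_iq_iq_i^T$ is constant along a solution, then the solution is a relative equilibrium.
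\end{corollary}

\begin{proof}
Since $I=\operatorname{tr}S$ is constant, so are $\mu$ and $K$. The companion given by Lemma \ref{maximum} lies in the Zariski closure of the solution, so it has the same $S$, $C$ and $K$. Its Gram matrix $(q_i\cdot q_j)$ is constant. At a fixed time, $q_i\mapsto v_i$ therefore defines a linear map on the span of the $q_i$, and this map extends to a skew matrix $W$. The quantity
\[
\sum m_i|v_i-Wq_i|^2=K-\operatorname{tr}(WC^T)+\operatorname{tr}(WSW^T)
\]
depends only on $S,C,K$. So it vanishes at all times along the original solution, which thus satisfies $\dot q_i=Wq_i$.
\end{proof}

\section{Only finitely many exponents are exceptional}\label{sectfin}

For $\alpha<0$ the function $\Phi$ used above need not be bounded. We use instead the distance to a point in the space of couplings, together with an induction on the number of bodies. For $x\in\R^\E$ we write $s^x=\prod s_e^{x_e}$, and similarly $u^x$ and $c^x$. Logarithms of vectors are taken coordinatewise.

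\begin{theorem}\label{negative}
Let $d\le3$. Suppose that $\alpha<0$ is transcendental, or algebraic of degree greater than $N(N-1)/2$. Then, for all positive masses and couplings, every solution of \eqref{newton} with constant configurational measure is homographic.
\end{theorem}

\begin{proof}
By Lemma \ref{sundman}, a counterexample is a trajectory of constant measure with $A\ne0$. For a counterexample $\gamma$, define the subspace and the lattice
\[
H(\gamma)=\{x\in\R^\E:s^x\circ\gamma\text{ is a power function}\},\qquad
\Lambda(\gamma)=H(\gamma)\cap\Z^\E .
\]
The hypothesis on $\alpha$ persists when $N$ decreases. So we may choose a counterexample $\gamma^*$ with the least possible $N$ and, subject to this, with $\Lambda=\Lambda(\gamma^*)$ of greatest rank. Stars will denote values along $\gamma^*$. Let $L=\Lambda^\perp\subseteq\R^\E$. By Lemma \ref{shape}, $L\ne0$.

Let $\mathcal F$ be the set of companions $\gamma$ of $\gamma^*$ such that
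\[
\log s(t)-\log s^*(t)\in L\quad(t\in T),\qquad
z(\gamma):=\log c-\log c^*\in L .
\]
Every $\gamma\in\mathcal F$ is a counterexample with $\Lambda(\gamma)\supseteq\Lambda$. By the maximality of the rank,
\begin{equation}\label{perp}
\Lambda(\gamma)\perp L\qquad(\gamma\in\mathcal F).
\end{equation}
Let $Z=z(\mathcal F)\subseteq L$, and note that $0\in Z$.

\smallskip
\emph{The set $Z$ is closed.} Take a sequence in $\mathcal F$ whose couplings converge to positive limits. The velocities are locally uniformly bounded, so along a subsequence the positions converge locally uniformly on $T$. Choose a time at which the number $N'$ of distinct limiting positions is greatest. On an interval $T'$ around it, the partition of the bodies into clusters with equal limits is constant.

The centres of mass of the clusters feel only the forces between different clusters, and these converge locally uniformly on $T'$. So the centres converge in $C^2$ to a solution of \eqref{newton} with $N'$ bodies, whose masses and couplings are sums of the original masses and of the limiting couplings. Within a cluster the distances and the $u_e$ tend to zero, while the velocities stay bounded. Hence the limit has the same $I,U,C$ as $\gamma^*$. By the first two equations of \eqref{radial} it also has the same $J$ and $K$. It is therefore a counterexample, so $N'=N$. By Lemma \ref{nocoll} and analyticity, it extends to a member of $\mathcal F$.

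\smallskip
\emph{The set $Z$ is not all of $L$.} Let $\E'$ be the set of $e$ whose coordinate is not identically zero on $L$. At a fixed time, for $\gamma\in\mathcal F$, put $x=\log u-\log u^*$ and $y=\log s-\log s^*$. Then $x,y\in L$ and $z=x+\beta y$. Since $U$ and $I$ are fixed,
\[
\sum_{e\in\E'}u_e^*(\exp x_e-1)=0,\qquad
\sum_{e\in\E'}m_es_e^*(\exp y_e-1)=0 .
\]
So all $x_e$ and $y_e$ are at most some constant $b$, and $x_e\ge0$ for at least one $e\in\E'$. For that $e$ we have $z_e\ge\beta b$.

If some vector of $L$ is negative on all of $\E'$, its large multiples therefore lie outside $Z$. If there is no such vector, then by the separation theorem there is a nonzero vector $w\perp L$ with nonnegative entries, supported on $\E'$. Take $e$ with $w_e>0$. The relations $w\cdot x=w\cdot y=0$ bound $x_e$ and $y_e$ from below. So $z_e$ is bounded on $Z$, although it is unbounded on $L$.

\smallskip
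\emph{A nearest point gives a contradiction.} Choose $p\in L\setminus Z$, and choose $\gamma\in\mathcal F$ minimising $|z(\gamma)-p|$. Then $a=p-z(\gamma)$ is a nonzero vector of $L$. Write
\[
(a,\beta a)=\sum_j\lambda_j\,(n_j,n_j'),\qquad n_j,n_j'\in\Z^\E,
\]
with the $\lambda_j$ linearly independent over $\Q$. With $f_j=u^{n_j}s^{n_j'}$, the first integral $\Phi=a\cdot\log c$ equals $\sum\lambda_j\log f_j$.

Let $\pi$ consist of $I,J,K,U$ and the monomials $s^n,u^n$ for $n$ in a basis of $\Lambda$. These are all radial along $\gamma$. Consider a point of $Y(\gamma)\cap P_+$ at which $\pi=\pi(\gamma(t))$. By Lemma \ref{companion}, its trajectory is a companion lying in $Y(\gamma)$. If $s^n=bI^g$ along $\gamma$, then $I\,X(s^n)-2gJs^n\in\p(\gamma)$. So the values of $s^n$ along the two trajectories agree at all times, and the values of $c^n=u^n(s^n)^\beta$ agree as well. Hence the new trajectory belongs to $\mathcal F$. The minimality of $|z(\gamma)-p|$ now gives hypothesis (b) of Theorem \ref{critical}. So each $f_j\circ\gamma$ is a power function, that is,
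\[
n_j'-\beta n_j\in H(\gamma).
\]

Let $\varphi:\R\to\Q$ be any $\Q$-linear map, applied to vectors coordinatewise. Then
\[
\varphi(\beta a)-\beta\varphi(a)=\sum_j\varphi(\lambda_j)(n_j'-\beta n_j)\in H(\gamma).
\]
Applying this to the maps $x\mapsto\varphi(\beta^kx)$ shows inductively that $\varphi(\beta^ka)\equiv\beta^k\varphi(a)$ modulo $H(\gamma)$. The vectors $\varphi(\beta^ka)\in\Q^\E$, for $0\le k\le|\E|$, are linearly dependent over $\Q$. Hence $R(\beta)\varphi(a)\in H(\gamma)$ for some nonzero rational polynomial $R$ of degree at most $|\E|$. By hypothesis $R(\beta)\ne0$, so $\varphi(a)\in H(\gamma)$.

Choosing $\varphi$ with $\varphi(\lambda_i)=\delta_{ij}$ gives $n_j\in\Lambda(\gamma)$ for every $j$. By \eqref{perp}, $a=\sum\lambda_jn_j$ is orthogonal to $L$. This is impossible, since $0\ne a\in L$.
\end{proof}

The exponent enters $X$ polynomially. This turns the preceding results into a finiteness statement.

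\begin{theorem}\label{finite}
For $N\ge2$, let $E_N$ be the set of $\alpha\in\R$ for which \eqref{newton} has a non-homographic solution of constant measure in $\R^3$, for some positive masses and couplings. Then $E_N$ is finite. Its elements are algebraic, and its positive elements are rational.
\end{theorem}

\begin{proof}
Regard $\alpha$ and the masses as variables. Let $\Sigma$ be the set of all $(\alpha,m,q,v,u)$ with $m_i>0$ and $(q,v,u)\in P_+$ such that
\[
X^nG=0\ \text{ for all }n\ge0,\qquad X(s_e/I)\ne0\ \text{ for some }e .
\]
By analyticity, $E_N$ is the projection of $\Sigma$ to the $\alpha$-axis. The functions $X^nG$ lie in the Noetherian ring $\Q[\alpha,m_i^{\pm1},q,v,u,s_e^{-1}]$, so finitely many of these equations suffice. Thus $\Sigma$ is semialgebraic.

Projections of semialgebraic sets are semialgebraic, by the Tarski--Seidenberg theorem \cite{BCR98}. So $E_N$ is a finite union of points and intervals. By Theorems \ref{main} and \ref{negative} it contains no transcendental number, and hence no interval of positive length. The last assertion follows from Theorem \ref{main}.
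\end{proof}

\begin{corollary}
Let $N\ge2$, $d\le3$ and $c_{ij}=m_im_j$.
\begin{enumerate}
\item Both conjectures hold for all positive masses when $\alpha$ is outside the finite set $E_N\cup\{2\}$. In particular, there is an $\varepsilon_N>0$, independent of the masses, such that they hold for $0<|\alpha-1|<\varepsilon_N$.
\item For $\alpha=0$, both conjectures hold for all positive masses outside the zero set of a nonzero polynomial.
\end{enumerate}
\end{corollary}

\begin{proof}
The proof of Corollary \ref{saari} deduces the first conjecture from the second for any $\alpha\ne2$. This gives (1). For (2), intersect $\Sigma$ with $\{\alpha=0,\ u_e=m_e\}$ and project to the space of masses. The image is semialgebraic, and it has empty interior by Theorem \ref{main}. So it lies in an algebraic hypersurface.
\end{proof}

One might hope that the conjectures fail only for $\alpha=\pm2$. The following examples show that this is false, and that $E_N$ has at least $\lfloor N/2\rfloor-1$ elements. The case $k=1$ is the harmonic potential, considered in \cite{San04}. Even powers also admit continua of central configurations \cite{Nur26}.

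\begin{theorem}\label{examples}
Let $k\ge1$ be an integer and let $N\ge2k+2$. For $\alpha=-2k$, both conjectures fail for $N$ unit masses in the plane with unit couplings.
\end{theorem}

\begin{proof}
Use complex notation. A unit mass at $w$ gives a body at $z$ the acceleration $(w-z)^k(\bar w-\bar z)^{k-1}$, and this expression vanishes at $z=w$. For $w=Re^{i\theta}$ it is a trigonometric polynomial of degree $k$ in $\theta$. Summing over a regular $n$-gon of radius $R$ centred at the origin, with $n>k$, leaves only the constant term:
\[
-nz\sum_{l=0}^{k-1}\binom kl\binom{k-1}{l}R^{2l}|z|^{2(k-1-l)} .
\]
This is an attracting central field that does not depend on the orientation of the polygon.

Place the bodies on two concentric regular polygons of different radii, each with more than $k$ vertices. Let each polygon rotate at the speed of a circular orbit in the total field, the two in opposite senses. This is a collision-free solution. It has constant $I$, and so constant measure, as in the proof of Corollary \ref{saari}. The distances between vertices of different polygons are not constant.
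\end{proof}

\section{Conclusion}

For any number of bodies and any positive masses, both of Saari's conjectures hold for all positive irrational exponents (Theorem \ref{main}). For each $N$ they hold outside a finite set of real exponents (Theorem \ref{finite}), and this set must grow with $N$ (Theorem \ref{examples}). So the genericity that Schmah and Stoica found in infinite-dimensional function spaces already occurs in the one-parameter family of power laws, uniformly in the masses. For the logarithmic potential it occurs in the masses alone.

The Newtonian conjecture is not proved here. When $\alpha$ is rational, a power of each $c_e=u_es_e^\beta$ belongs to $\A$. The couplings are then constant on the Zariski closure of a trajectory, and maximising $\Phi$ gives no information. Theorem \ref{examples} shows that some negative rational exponents really are exceptional, and Roberts' examples \cite{Rob06} show that the signs of the masses matter at $\alpha=1$. What our results do show is that a Newtonian counterexample would be isolated in the exponent: it could not be continued to nearby values of $\alpha$, even if all masses and couplings were allowed to change. We know of no positive element of any $E_N$.

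We also leave open the sums of several powers proposed in \cite{SS07}, and constant scalar inertia in dimension $d\ge4$. In the first case $K$ need not be constant when $I$ is. In the second, relative equilibria need not give equality in Sundman's inequality. In both, the method would need a replacement for the invariant $A$.

\end{document}
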